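# Prime and integer zeros of systems of forms in linearly many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula for the prime zeros of every nonsingular system of $R$ forms of degrees between $2$ and $D$ in $n\ge 2^{17D^3}R$ variables. The best previous bound had order $R^5$. We also prove the formula for integer zeros under a rank condition linear in $R$, for arbitrary degrees and with no genericity hypothesis. The proofs build on Yeon's idea of differencing while keeping equations as constraints.

## 1. Introduction

Let $F$ be a system of $R$ forms in $\mathbb Z[x_1,\dots,x_n]$ with degrees in $[2,D]$. Write $F_d$ for the tuple of the $r_d$ forms of degree $d$, and put $\mathcal D=\sum_d dr_d$. The system is *nonsingular* if its Jacobian has rank $R$ at every nonzero complex zero.

For fixed $D$, how fast must $n$ grow with $R$ for the prime zeros, or the integer zeros, to obey the expected asymptotic formula?

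### Previous results

**Primes (the Birch–Goldbach problem).** Cook and Magyar [CM] treated forms of equal degree, and Yamagishi [Ya] treated differing degrees, both with very large $n$. Liu and Zhao [LZ] obtained a bound of order $R^5$ for equal degrees, and Liu and Xie [LX1] extended it to differing degrees. The best bound I know for general nonsingular systems is that of Liu and Xie [LX2]:
$$n\ge D^24^{D+2}R^5 .$$

**Integers.** The theorems of Birch [Bi] (equal degrees) and of Browning and Heath-Brown [BHB] (differing degrees) need $n$ of order $R^2$. Rydin Myerson obtained linear bounds for quadrics [RM1], for cubics [RM2], and for *generic* forms of one degree $d\ge4$ [RM3]. Kim and Yeon [KY] reached $n\ge 4R+1$ for quadrics. Yeon [Ye] improved [BHB] for two forms.

### New results

For a form $G$, let $\operatorname{rk}G$ be the codimension of $\{\nabla G=0\}$ in $\mathbb C^n$. Let $\operatorname{rk}F$ be the minimum of $\operatorname{rk}(a\cdot F_d)$ over all $d$ and all nonzero $a\in\mathbb C^{r_d}$. If $F$ is nonsingular, the cone $\{\nabla(a\cdot F_d)=0\}$ meets $\{F=0\}$ only at the origin, so $\operatorname{rk}F\ge n-R$.

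Write $e(t)=e^{2\pi it}$. For $w\in C_c^\infty(\mathbb R^n)$ and compact open $E\subset\mathbb Z_p^n$, the local densities are
$$\mu_\infty(w)=\int_{\mathbb R^R}\int_{\mathbb R^n}w(x)e(\beta\cdot F(x))\,dx\,d\beta,\qquad 
\mu_p(E)=\lim_{j\to\infty}p^{jR}\operatorname{vol}\{x\in E:F(x)\equiv0\bmod p^j\}.$$

**Theorem 1.** *Let $F$ be nonsingular with $n\ge2^{17D^3}R$, and let $0\le w\in C_c^\infty((0,1)^n)$. For every $A>0$,*
$$\sum_{\substack{x_1,\dots,x_n\text{ prime}\\F(x)=0}}w(x/P)\prod_i\log x_i
=\Big(\mu_\infty(w)\prod_p\frac{\mu_p((\mathbb Z_p^\times)^n)}{(1-1/p)^n}+O_A\big((\log P)^{-A}\big)\Big)P^{n-\mathcal D}.$$
*The product converges absolutely. If $F$ has a zero in $(0,\infty)^n$ and in every $(\mathbb Z_p^\times)^n$, then it has infinitely many zeros in primes.*

**Theorem 2.** *Let $\operatorname{rk}F\ge2^{15D^3}R$ and $w\in C_c^\infty(\mathbb R^n)$. There is $\delta>0$ such that, uniformly in $M\ge1$ and $u\in\mathbb Z^n$,*
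$$\sum_{\substack{x\equiv u\bmod M\\F(x)=0}}w(x/P)=\Big(\mu_\infty(w)\prod_p\mu_p(u+M\mathbb Z_p^n)+O(MP^{-\delta})\Big)P^{n-\mathcal D}.$$
*In particular, if $F$ is nonsingular and $n\ge(2^{15D^3}+1)R$, then the projective variety $F=0$ satisfies the Hasse principle and weak approximation.*

The two theorems are linked by a generalised von Neumann inequality on the variety. For real $g$ supported on $[1,P]\cap\mathbb Z$, the Gowers norm is given by
$$\|g\|_{U^m}^{2^m}=P^{-m-1}\sum_{x,h_1,\dots,h_m}\ \prod_{J\subset[m]}g\Big(x+\sum_{j\in J}h_j\Big).$$

**Theorem 3.** *Let $F,w$ be as in Theorem 1. There is $c>0$ such that, for all $g_1,\dots,g_n:\mathbb Z\to[-1,1]$ supported on $[1,P]$,*
$$P^{\mathcal D-n}\sum_{F(x)=0}w(x/P)\prod_ig_i(x_i)\ll\min_i\|g_i\|_{U^{4D}}^{c}+P^{-c}.$$

Linear growth in $R$ is the correct order. Indeed $\mathcal D\ge 2R$, and if $n\le\mathcal D$ the multiples of one nonzero integer zero already outnumber $P^{n-\mathcal D}$. I have not optimised the dependence on $D$, and the earlier bounds remain better when $R$ is small in terms of $D$.

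Yeon [Ye] mentions unpublished work of Rydin Myerson that improves [BHB] for many equations by "$p$-adic repulsion". I have not seen its statement, and it may overlap with Theorem 2.

### Method and credit

Yeon's idea [Ye] is to keep the lower-degree equations as constraints during Weyl differencing. Each Cauchy–Schwarz step then costs only the number of points on a multilinear variety. We use this step in Lemma 7 and again in Theorem 3.

In [Ye] the remaining constraints are eventually discarded. For $R$ forms that would lose a factor $P^{O_D(R)}$. Instead, we reduce to sums on multilinear varieties (§4) and shrink those sums to a small scale $p$ with no multiplicative loss (§3). Discarding the constraints at that scale costs only $p^{O_D(R)}$, which a rank linear in $R$ can absorb.

Repulsion is Rydin Myerson's idea [RM1], and the phrase quoted above suggested the form it takes in Lemma 5. Lemma 4 is an analogue of Davenport's shrinking lemma, proved with Gaussian lattice sums as in [Ba]. The weighted box inequality in §4 follows [GT, CFZ]. Lemma 10 uses the determinant method of [BP]. Apart from the fundamental lemma of the sieve, the only input about primes is their Gowers uniformity, stated in §8.

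## 2. Conventions

Throughout, $P$ is large and $\mathbb T=\mathbb R/\mathbb Z$. We use the following standard facts.

**(G1)** A variety of codimension at least $c$ in $\mathbb A^N$, defined by boundedly many equations of bounded degree, has $O(L^{N-c})$ integer points in any cube of side $L\ge1$. Over $\mathbb F_p$, such a variety has $O(p^{N-c})$ points.

**(G2)** The zero set of polynomials of degree at most $k$ has dimension at most that of the zero set of their degree-$k$ parts.

**(G3)** If $H$ is a subspace of codimension $c$, then $\operatorname{rk}G-2c\le\operatorname{rk}(G|_H)\le\operatorname{rk}G$.

For the first inequality in (G3), note that $c$ further equations on the singular locus of $G|_H$ force $\nabla G=0$. For the second, let $\pi$ be a projection onto $H$. Apply semicontinuity of fibre dimension to the singular loci of $G\circ(\pi+t(1-\pi))$ as $t\to0$.

In §§3–6 we assume $\sigma:=\operatorname{rk}F\ge2^{15D^3}R$. Put $t_*=2D^2+D$, and for $0\le t\le t_*$ put
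$$m_t=4^{D(t_*+1-t)},\qquad W=Dm_0R,\qquad\kappa_t=8^{D(t_*+1-t)}W.$$
Since $5D(t_*+1)+D+3+\log_2D\le15D^3$, we have
$$\sigma\ge2^{D+3}\kappa_0.\tag{1}$$

Let $f_d$ be any tuple of integer polynomials of degree $d$ with leading part $F_d$. Implied constants may depend on $F$ and on fixed cutoffs. In §§3–4 they do not depend on the lower-order terms of $f_d$.

Let $\Delta_hf(x)=f(x+h)-f(x)$, and let $T_d(h_1,\dots,h_d)=\Delta_{h_1}\cdots\Delta_{h_d}F_d$. This is multilinear. For $a\ne0$,
$$\operatorname{codim}\{(h_1,\dots,h_{d-1}):a\cdot T_d(h_1,\dots,h_{d-1},\cdot)=0\}\ge\sigma,\tag{2}$$
as one sees by intersecting this cone with the diagonal. By constructibility, (2) also holds over $\overline{\mathbb F}_p$ for all nonzero $a$ and all primes $p\ge p_0$. Here $p_0$ is a sufficiently large fixed prime.

### Configurations

A *configuration* consists of a finite set $I$ and a set $\mathcal C$ of *constraints* $(k,S)$, where $2\le k\le D$, $S\subset I$ and $|S|\le k$. Its variables are $x\in\mathbb Z^n$ and $h_i\in\mathbb Z^n$ for $i\in I$. We write $h_S=(h_i)_{i\in S}$.

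The constraint $(k,S)$ has *degree* $k$. It stands for the $r_k$ equations
$$\Delta_Sf_k(x)=0,\qquad \Delta_S=\prod_{i\in S}\Delta_{h_i}.$$
It is *multilinear* if $|S|=k$. In that case it reads $T_k(h_S)=0$ and does not involve $x$.

The *size* of a configuration is $\max(|I|,|\mathcal C|)$. All our configurations have size at most $m_0$, so $\sum_{(k,S)\in\mathcal C}kr_k\le W$.

For $2\le d\le D$, a *$d$-marking* consists of disjoint nonempty *blocks* $Y_1,\dots,Y_d\subset I$ and signed sums $y_j=\sum_{i\in Y_j}\pm h_i$. We require that, for every constraint $(k,S)$, the set $S$ meets each block at most once and misses at least one block.

A constraint is *internal* if it is multilinear and $S\subset\bigcup Y_j$. Otherwise it is *external*. Internal constraints have degree at most $d-1$. A marked configuration is *pure* if $I=\bigcup Y_j$ and all its constraints are internal.

## 3. Shrinking and repulsion on multilinear varieties

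Let $\rho(v)=\exp(-\pi\|v\|_2^2)$. Consider a configuration whose constraints are all multilinear. Suppose $I$ is partitioned into sets $Y_1,\dots,Y_s$, each meeting every constraint at most once. Let $c_j$ be the number of scalar equations involving $h_{Y_j}$, so that $\sum c_j\le W$.

For a real function $\phi(h)$ that is linear in each $h_{Y_j}$, define
$$Z(L_1,\dots,L_s;\phi)=\sum_{h\text{ satisfying }\mathcal C}e(\phi(h))\prod_jL_j^{c_j-n|Y_j|}\rho(h_{Y_j}/L_j).$$

**Lemma 4 (shrinking).** *We have $Z\ge0$. Suppose $1\le L\le L_j\le L^2$ for all $j$. Let $u$ be a positive integer, and obtain $\mathbf L'$ from $\mathbf L=(L_j)$ by dividing one entry by a real number $\lambda\ge u$. Then*
$$Z(\mathbf L;\phi)\le Z(\mathbf L';u\phi)+O(L^{-\sigma/2}).$$

*Proof.* Suppose $L_j$ is the entry divided, and fix the variables outside $Y_j$. The constraints involving $h_{Y_j}$ define a lattice $\Gamma$. On it, $\phi$ is the inner product with some $\theta$ in the span of $\Gamma$. Poisson summation gives
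$$\Theta(B,\theta):=B^{-\operatorname{rank}\Gamma}\sum_{v\in\Gamma}\rho(v/B)e(\theta\cdot v)=\frac1{\operatorname{covol}\Gamma}\sum_{\xi\in\Gamma^*}\rho(B(\xi-\theta)).$$
This is positive, so $Z\ge0$. It is also nonincreasing in $B$. Since $u\Gamma^*\subset\Gamma^*$, we get
$$\Theta(B,\theta)\le\Theta(B/u,u\theta)\le\Theta(B/\lambda,u\theta).$$

If the $c_j$ linear equations in $h_{Y_j}$ are independent, then $\operatorname{rank}\Gamma=n|Y_j|-c_j$. Such choices of the other variables therefore contribute no more to $Z(\mathbf L;\phi)$ than to $Z(\mathbf L';u\phi)$. The remaining choices contribute nonnegatively to the latter. It suffices to bound their contribution to the former.

For such a choice there are $i\in Y_j$ and a nonzero family $(a_S)$ with
$$\sum_{S\ni i}a_S\cdot T_{|S|}(h_{S\setminus\{i\}},\cdot)=0.$$
Fix $(a_S)$, take a largest $S$ with $a_S\ne0$, and fix the variables outside $S$. All other terms have lower degree in $h_{S\setminus\{i\}}$. By (G2) and (2), the solutions have codimension at least $\sigma$. Letting $(a_S)$ vary, we find that the dependent locus has codimension at least $\sigma-W$.

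Apply (G1) on cubes of side $L$. The contribution is $\ll L^{W-\sigma}\prod_j L_j^{c_j}\le L^{3W-\sigma}\le L^{-\sigma/2}$. ∎

Take singleton sets $Y_j$ and $\phi=0$, and halve the scales in turn until they are below $4$. The errors form a geometric series. Hence every multilinear configuration satisfies
$$Z(L,\dots,L;0)\ll1\qquad(L\ge1).\tag{3}$$

For a pure $d$-marked configuration and $\gamma\in\mathbb T^{r_d}$, put
$$Z_L(\gamma)=Z\big(L,\dots,L;\gamma\cdot T_d(y_1,\dots,y_d)\big).$$

**Lemma 5 (repulsion).** *For primes $p_0\le p\le L$, the set $\{\gamma:Z_L(\gamma)>\frac14p^{-\kappa_0}\}$ has measure at most $(p^{2d}L^{-d})^{r_d}$.*

*Proof.* Define
$$\mathfrak a(\gamma)=\sup_b\Big|p^{-dn}\sum_{v_1,\dots,v_d\in[0,p)^n}e(\gamma\cdot T_d(v))\prod_jb_j(v)\Big|,$$
where $|b_j|\le1$ and $b_j$ does not depend on $v_j$. Translating $v$ changes $T_d(v)$ only by terms that each omit some $v_j$. Such terms can be absorbed into the $b_j$. This has two consequences.

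First,
$$Z_p(\gamma)\ll p^W\mathfrak a(\gamma).\tag{4}$$
To see this, choose one variable in each block, fix the others, and split the chosen variables into cubes of side $p$. The indicator of each constraint omits a chosen variable. It can therefore be absorbed into the $b_j$, as can the Gaussians divided by their suprema on the cubes. These suprema are summable.

Second, for $a\in\mathbb Z^{r_d}\setminus p\mathbb Z^{r_d}$,
$$\mathfrak a(\gamma)\,\mathfrak a(\gamma+a/p)\ll\mathfrak a(a/p)\ll p^{-\sigma/2^d}.\tag{5}$$
For the first inequality, multiply a sum for $\gamma+a/p$ in $v$ by the conjugate of a sum for $\gamma$ in $v'$, and fix $v'-v$. For the second, $d$ applications of Cauchy–Schwarz bound $\mathfrak a(a/p)^{2^d}$ by the average of $e(a\cdot T_d(v)/p)$ over $\mathbb F_p^{dn}$. This average is $O(p^{-\sigma})$ by (2) and (G1).

Now let $p^\ell\le L<p^{\ell+1}$ and $J=d(\ell-1)$. Use Lemma 4 to shrink all scales to $p^\ell$. Then divide them by $p$ in turn until all equal $p$. At each of these last $J$ steps we may choose $u=1$ or $u=p$. Therefore
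$$Z_L(\gamma)\le Z_p(p^j\gamma)+O(p^{-\sigma/2})\qquad(0\le j\le J).$$
By (4), every $\gamma$ in our set satisfies $\mathfrak a(p^j\gamma)\gg p^{-\kappa_0-W}$ for $0\le j\le J$.

Suppose two elements of the set differ by a nonzero $\beta\in(p^{-J-1}\mathbb Z/\mathbb Z)^{r_d}$. Some $p^j\beta$ with $0\le j\le J$ has order $p$. Then (5) gives $p^{-2\kappa_0-2W}\ll p^{-\sigma/2^d}$, which contradicts (1) for $p\ge p_0$.

So the set meets each coset of this subgroup at most once, and its measure is at most $p^{-(J+1)r_d}$. Finally, $p^{J+1}\ge L^dp^{-2d}$. ∎

Let $\mathfrak E_d(p)$ be the set of $\gamma\in\mathbb T^{r_d}$ such that $Z_P(\gamma)>p^{-\kappa_0}$ for some pure $d$-marked configuration of size at most $m_0$. If $r_d=0$, let it be the whole one-point torus.

Let $\mathfrak M_d(Q)$ be the set of $\gamma\in\mathbb T^{r_d}$ within $QP^{-d}$, in the supremum norm, of a point of order at most $Q$.

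**Lemma 6.** *For $p_0\le p\le P$ we have $\operatorname{meas}\mathfrak E_d(p)\ll(p^{2d}P^{-d})^{r_d}$. There is a constant $C_1$ such that $\mathfrak E_d(p)\subset\mathfrak M_d(p^{C_1})$ whenever $p_0\le p\le P^{1/C_1}$.*

*Proof.* Up to relabelling there are finitely many configurations, so Lemma 5 gives the first claim.

Suppose $Z_P(\gamma)>\eta:=p^{-\kappa_0}$. Put $U=p^{(2d+\kappa_0)R+1}$ and $L=P/U$. For large $C_1$ we have $L\ge P^{1/2}\ge p$. Then $d$ applications of Lemma 4 give $Z_L(u\gamma)\ge\eta/2$ for $1\le u\le U$.

By (3) at scale $2L$, the function $Z_L$ has Lipschitz constant $O(L^d)$. Hence $Z_L>\eta/4$ on the cube of side $c\eta L^{-d}$ centred at each $u\gamma$, for a small constant $c>0$. If these cubes were disjoint, Lemma 5 would give $U(c\eta)^{r_d}\le p^{2dr_d}$, which is false. Two of them therefore meet. Thus $\|q\gamma\|\le U^dP^{-d}$ for some $1\le q\le U$. ∎

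## 4. Differencing with the constraints retained

Fix a smooth compactly supported $\omega:\mathbb R^n\to[0,1]$ equal to $1$ on a large ball. For a configuration, write
$$\mathbb E\,G=P^{-n(|I|+1)}\sum_{x,h}\omega(x/P)\prod_{i\in I}\rho(h_i/P)\,G(x,h),\qquad
\nu_{\mathcal C}=\prod_{(k,S)\in\mathcal C}P^{kr_k}\mathbf 1[\Delta_Sf_k(x)=0].$$
Partial averages are defined in the same way. By (3), $\mathbb E\nu_{\mathcal C}\ll1$ if all the constraints are multilinear.

For a $d$-marked configuration, put
$$A(\gamma)=\sup_b\Big|\mathbb E\,\nu_{\mathcal C}\,e(\gamma\cdot T_d(y_1,\dots,y_d))\prod_{j=1}^db_j(x,h)\Big|,$$
where $|b_j|\le1$ and $b_j$ does not depend on $h_{Y_j}$. Our aim is to show that $A$ is small outside $\mathfrak E_d(p)$.

We first explain how to remove constraints of one degree $k$. Let $I_0\subset I$, and suppose $\mathcal C=\mathcal C_0\sqcup\mathcal C_1\sqcup\mathcal C_2$, where:

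- the constraints in $\mathcal C_0$ are multilinear with $S\subset I_0$;
- the constraints in $\mathcal C_1$ have degree less than $k$;
- the constraints in $\mathcal C_2$ have degree $k$, and none is multilinear with $S\subset I_0$.

Let $g$ be a function of $h_{I_0}$ with $|g|\le1$, and let $\xi\in\mathbb T^n$. For $\boldsymbol\gamma=(\gamma_S)\in(\mathbb T^{r_k})^{\mathcal C_2}$, put
$$B(\boldsymbol\gamma)=\mathbb E\,\nu_{\mathcal C_0\cup\mathcal C_1}\,g\,e\Big(\xi\cdot x+\sum_{(k,S)\in\mathcal C_2}\gamma_S\cdot\Delta_Sf_k(x)\Big).$$
With $d^*\boldsymbol\gamma=P^{kr_k|\mathcal C_2|}d\boldsymbol\gamma$, orthogonality gives
$$\mathbb E\,\nu_{\mathcal C}\,g\,e(\xi\cdot x)=\int B\,d^*\boldsymbol\gamma.\tag{6}$$

**Lemma 7.** *For each $(k,S)\in\mathcal C_2$ there is a $k$-marked configuration, independent of $P,g,\xi$, whose function $A_S$ satisfies*
$$|B(\boldsymbol\gamma)|^{2^{k-|S|}}\ll A_S(\gamma_S).$$
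*Its size is at most $2^D$ times the original size. Its constraints are those of $\mathcal C_0$ together with constraints of degree less than $k$.*

*Suppose further that $\kappa\ge2^{D+2}W$, and that $A_S(\gamma)\ll p^{-\kappa}$ for all $S$, all primes $p_0\le p\le P$ and all $\gamma\notin\mathfrak E_k(p)$. Then for these primes, with $X(p)=\mathfrak E_k(p)^{\mathcal C_2}$,*
$$\int_{X(p)}d^*\boldsymbol\gamma\ll p^{2W},\qquad\int_{X(p)^c}|B|\,d^*\boldsymbol\gamma\ll p^{-\kappa/2^{D+1}}.\tag{7}$$

*Proof.* Put $\ell=k-|S|$. Since $k\ge2$, any bounded function of a single vector variable can be absorbed into the $b_j$, at the cost of a constant factor.

*The case $\ell=0$.* Mark the elements of $S$ as singleton blocks in $(I,\mathcal C_0\cup\mathcal C_1)$. Some $i\in S$ lies outside $I_0$, so both $g$ and $\mathcal C_0$ omit $h_i$. Each constraint in $\mathcal C_1$ involves fewer than $k$ indices, so it misses a block. Every other $(k,S')\in\mathcal C_2$ has $S'\not\supset S$, so its phase can be absorbed into the $b_j$. Hence $|B|\le A_S(\gamma_S)$.

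*The case $\ell\ge1$.* We difference $\ell$ times in $x$, following Yeon. At each step the expression has the form $\mathbb E\,\nu'\nu''g'(h)G(x,h)$. Here $g'\ll1$, the factor $\nu'$ contains the multilinear constraints, and $\nu''$ contains the others. By Cauchy–Schwarz and (3), its squared modulus is
$$\ll\mathbb E_h\,\nu'\,|\mathbb E_x\,\nu''G|^2.$$
Expand the square, and write the two copies of $x$ as $x$ and $x+h_i$, where $i$ is a new index. A constraint $(k',S')$ holds at both points exactly when $(k',S')$ and $(k',S'\cup\{i\})$ both hold at $x$. The normalising powers of $P$ agree. Since $h_i=O(P)$, we may insert its Gaussian weight at the cost of a bounded function of $h_i$.

Let $N$ be the set of the $\ell$ new indices. After $\ell$ steps, $g$ has disappeared. Apart from a function of one variable, the phase is
$$\sum_{(k,S')\in\mathcal C_2}\gamma_{S'}\cdot\Delta_{S'\cup N}f_k(x).$$
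Mark the $k$ elements of $S\cup N$ as singleton blocks. The term $S'=S$ is $\gamma_S\cdot T_k(h_{S\cup N})$. The terms with $S'\supsetneq S$ vanish, and all other terms omit a block. The constraints in $\mathcal C_0$ miss $N$. All other constraints have degree less than $k$, so they also miss a block.

The remaining factors are translates $\omega((x+\sum_{i\in J}h_i)/P)$ with $\emptyset\ne J\subset N$. Fourier inversion writes their product as an integral of linear phases with total mass $O(1)$. These phases can be absorbed into the $b_j$. This proves the first assertion.

*Proof of (7).* The first bound follows from Lemma 6. For the second, choose primes $p=q_0<\dots<q_s\le P$ with $2q_i<q_{i+1}\le4q_i$ and $q_s>P/4$. Put $X_i=X(q_i)$, and let $X_{s+1}$ be the whole torus.

The sets $X_{i+1}\setminus X_i$ cover $X(p)^c$. The $i$th has $d^*$-measure $O(q_i^{2W})$, and on it $|B|\ll q_i^{-\kappa/2^D}$. Summing the geometric series gives the result. ∎

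A $d$-marked configuration has *type* $(d,k)$, where $1\le k\le D$, if all its external constraints have degree at most $k$. Type $(d,1)$ means that there are none. Put
$$t(d,k)=D\max(2d-1,2k)+k\le t_*.$$
For $k\ge2$, each of the following types has a smaller value of $t$ than $(d,k)$:
$$(d,k-1),\qquad(k,\max(d,k)-1),\qquad(k',k'-1)\quad\text{for }2\le k'\le\max(d-1,k).\tag{8}$$
This is clear for the first. For the others, the maximum in the definition of $t$ drops by at least one, and the second entry is less than $D$.

**Proposition 8.** *Let $t=t(d,k)$. Every configuration of type $(d,k)$ and size at most $m_t$ satisfies*
$$A(\gamma)\ll p^{-\kappa_t}\qquad(p_0\le p\le P,\ \gamma\notin\mathfrak E_d(p)).$$

*Proof.* We use induction on $t$. Put $\kappa=\kappa_{t-1}=8^D\kappa_t$, so that $\kappa\ge2^{D+2}W$. We apply Lemma 7 only to configurations of size at most $2^Dm_t$. The configurations it produces have size at most $4^Dm_t=m_{t-1}$. So the induction hypothesis gives (7) whenever their types are among (8).

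*Step 1: masses.* Suppose $k\ge2$. We claim that $\mathbb E\nu\ll1$ for every configuration of size at most $2^Dm_t$ whose degrees are at most $\max(d-1,k)$.

Let $k'$ be its largest degree. Apply Lemma 7 with $I_0$ and $\mathcal C_0$ empty, $g=1$, $\xi=0$, and $\mathcal C_2$ the constraints of degree $k'$. The resulting type is $(k',k'-1)$. Now (6) and (7) with $p=p_0$ give $\mathbb E\nu\ll1+\mathbb E\nu_{\mathcal C_1}$. Repeating this for the lower degrees proves the claim.

*Step 2: removing the $b_j$.* Write $\nu_{\mathcal C}=\nu'\nu''$, where $\nu'$ contains the constraints that miss $Y_1$. By Cauchy–Schwarz,
$$\Big|\mathbb E\,\nu_{\mathcal C}\,e(\gamma\cdot T_d(y))\prod_jb_j\Big|^2\ll(\mathbb E\nu')\ \mathbb E\,\nu'\Big|\mathbb E_{h_{Y_1}}\nu''e(\gamma\cdot T_d(y))\prod_{j\ge2}b_j\Big|^2.$$
We have $\mathbb E\nu'\ll1$, by Step 1 if $k\ge2$ and by (3) if $k=1$.

Expanding the square replaces $Y_1$ by two copies, with opposite signs in the second. It also duplicates every constraint meeting $Y_1$. The result is again a configuration of type $(d,k)$. Its factors $b_2,\dots,b_d$ still omit their respective blocks.

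Repeating this for the other blocks gives
$$A(\gamma)^{2^d}\ll|V|,\qquad V=\mathbb E\,\nu_{\mathcal C'}\,e(\gamma\cdot T_d(y)),$$
for a configuration $\mathcal C'$ of type $(d,k)$ and size at most $2^Dm_t$.

If $k=1$, then $x$ and the unmarked variables do not occur in the integrand. Hence $V\ll Z_P(\gamma)\le p^{-\kappa_0}$ for a pure configuration, and we are done.

*Step 3: removing the external constraints of degree $k$.* Suppose $k\ge2$. Apply Lemma 7 to $\mathcal C'$. Take $I_0$ to be the union of the blocks, $\mathcal C_0$ the internal constraints, $\mathcal C_2$ the external constraints of degree $k$, $g=e(\gamma\cdot T_d(y))$ and $\xi=0$. The resulting type is $(k,\max(d,k)-1)$, so (7) holds.

Each phase $e(\gamma_S\cdot\Delta_Sf_k(x))$ omits a block of $\mathcal C'$. So $|B(\boldsymbol\gamma)|$ is at most the function $A(\gamma)$ of $\mathcal C'\setminus\mathcal C_2$, which has type $(d,k-1)$. By induction, $|B|\ll p^{-\kappa}$ everywhere. Thus
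$$V\ll p^{2W-\kappa}+p^{-\kappa/2^{D+1}}\ll p^{-\kappa/2^{D+1}}.$$
It follows that $A(\gamma)\ll p^{-\kappa/2^{2D+1}}\le p^{-\kappa_t}$. ∎

## 5. Reduction to the major arcs

**Proposition 9.** *Assume that the polynomials $P^{-d}f_d(Px)$ have bounded coefficients. Let $w$ be smooth and supported in a fixed ball, with bounded derivatives up to order $n+1$. There are constants $C,Q_0$, depending only on $F$ and these bounds, with the following property.*

*For $Q_0\le Q\le P^{1/C}$ there is a set $\mathfrak M=\prod_d\mathfrak M_d(Q_d)$, where each $Q_d\in[Q,Q^C]$ is a fixed power of $Q$, such that uniformly in $\xi\in\mathbb T^n$*
$$\sum_{f(x)=0}w(x/P)e(\xi\cdot x)=\int_{\mathfrak M}\sum_xw(x/P)e(\xi\cdot x+\alpha\cdot f(x))\,d\alpha+O(P^{n-\mathcal D}Q^{-1}).$$
*Moreover, $\operatorname{meas}\mathfrak M\ll Q^CP^{-\mathcal D}$. For $\alpha\in\mathfrak M$, the function $w(x/P)e(\alpha\cdot f(x))$ on $\mathbb Z^n$ is an integral of linear phases with total mass $O(Q^C)$.*

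*Proof.* Take $\omega=1$ on the support of $w$. Apply Lemma 7 with $I=\emptyset$, $\mathcal C_1=\{(k,\emptyset):k<d\}$ and $\mathcal C_2=\{(d,\emptyset)\}$. The resulting configuration has type $(d,d-1)$ and size at most $2^DD\le m_{t_*}$. By Proposition 8 and (7), uniformly in $\xi$,
$$P^{dr_d}\int_{\mathfrak E_d(p)^c}\big|\mathbb E\,\nu_{\mathcal C_1}e(\xi\cdot x+\alpha_d\cdot f_d(x))\big|\,d\alpha_d\ll p^{-1}.\tag{9}$$

Next suppose that $\alpha_k=\theta_k+P^{-k}\beta_k\in\mathfrak M_k(H)$ for all $k>d$, where $\theta_k$ has order at most $H$ and $|\beta_k|\le H$. Then $w(x/P)e(\sum_{k>d}\alpha_k\cdot f_k(x))$ is a product of two functions. One has modulus $1$ and period at most $H^D$. The other is a compactly supported function of $x/P$ whose derivatives of order $j\le n+1$ are $O(H^j)$. By Fourier inversion, the product is an integral of linear phases with total mass $O(H^{O(1)})$. Also $\operatorname{meas}\mathfrak M_k(H)\ll H^{O(1)}P^{-kr_k}$.

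Now treat $d=D,D-1,\dots,2$ in turn, with $1=Q_{D+1}\le Q_D\le\dots\le Q_2$. At stage $d$, write $\mathbf 1[f_d(x)=0]$ as an integral over $\alpha_d$ and restrict it to $\mathfrak M_d(Q_d)$. The equations of lower degree remain imposed.

By Lemma 6, $\mathfrak M_d(Q_d)$ contains $\mathfrak E_d(p)$ for a prime $p\asymp Q_d^{1/C_1}$. By (9) and the previous paragraph, the error at this stage is
$$\ll P^{n-\mathcal D}Q_{d+1}^{O(1)}Q_d^{-1/C_1}.$$
Choose $Q_D,\dots,Q_2$ to be successively large enough powers of $Q$. ∎

Taking $Q=Q_0$ gives the upper bound
$$\#\{x\in\mathbb Z^n:|x|\le P,\ F(x)=0\}\ll P^{n-\mathcal D}.\tag{10}$$

## 6. Local densities and the proof of Theorem 2

The usual estimates for the singular series and integral need a rank of order $R^2$, so we prove new ones.

Put $s=\sigma-R$. Let $v$ be a place of $\mathbb Q$. Let $U_v=\mathbb Z_p^n$ if $v=p$, and let $U_\infty$ be a fixed ball. Constants in this section are uniform in $v$.

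**Lemma 10.** *Let $a\in\mathbb Q_v^{r_d}$ have $|a|_v=1$ and one coordinate equal to $1$. Let $g$ be $\nabla(a\cdot F_d)$ plus any vector of polynomials over $\mathbb Q_v$ of degree less than $d-1$. Then*
$$\operatorname{vol}\{x\in U_v:|g(x)|_v\le\varepsilon\}\ll\varepsilon^{s/(2D)}.$$

*Proof.* We may assume that $\varepsilon$ is small. The cone on which the Jacobian of $F_d$ has rank less than $r_d$ has codimension at least $s$. Fix an injective integer linear map $\Psi:\mathbb C^s\to\mathbb C^n$ whose image meets this cone only at $0$.

The forms $G(z)=\nabla(a\cdot F_d)(\Psi z)$ vanish simultaneously only if $a=0$ or $z=0$. By the Nullstellensatz in $\mathbb Q[a,z]$, there is $N_0$ such that $a_i^{N_0}z^\nu$ lies in the ideal they generate for all $i$ and all $|\nu|=N_0$. Specialise $a$ and iterate. Every monomial in $z$ of degree $j$ is then a linear combination, with coefficients of $v$-adic size $O_j(1)$, of products
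$$G^\mu z^\nu,\qquad(d-1)|\mu|+|\nu|=j,\quad|\nu|<N_0.\tag{11}$$

Let $B=\lfloor c\varepsilon^{-1/(2D)}\rfloor$, with $c>0$ small. Put $\lambda=1/B$ if $v=\infty$, and $\lambda=1$ otherwise. For any $x_0$, the vector $\widetilde G(z)=\lambda^{1-d}g(x_0+\lambda\Psi z)$ equals $G(z)$ plus terms of lower degree. We claim that only $O(1)$ integer points $z\in[0,B)^s$ satisfy $|g(x_0+\lambda\Psi z)|_v\le\varepsilon$.

Suppose $z_1,\dots,z_M$ are distinct such points, where $M$ is a large constant. By interpolation, there are monomials $b_1,\dots,b_M$ with $\Delta=\det(b_j(z_i))\ne0$. Choose them so that $E=\sum\deg b_j$ is minimal. Then $E\le M^2$. Since the monomials are distinct, $E\ge2MN_0$ if $M$ is large enough.

Express each $b_j$ by (11) and replace $G$ by $\widetilde G$. This changes $b_j$ only in lower degree, so by minimality it does not change $\Delta$. Now expand the determinant. Each term contains at least $(E-MN_0)/(d-1)\ge E/(2D)$ factors from $\widetilde G$.

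If $v=\infty$, this gives $1\le|\Delta|\ll B^E\varepsilon^{E/(2D)}$. If $v=p$, it gives $B^{-E}\ll|\Delta|^{-1}\le|\Delta|_p\ll\varepsilon^{E/(2D)}$. Both are impossible for small $c$, which proves the claim. Averaging over $x_0$ shows that the volume is $O(B^{-s})$. ∎

Let $e_v$ be the standard additive character of $\mathbb Q_v$. Put $w_\infty=w$ and $w_p=\mathbf 1_{\mathbb Z_p^n}$.

**Lemma 11.** *For $\gamma\in\mathbb Q_v^R$ with $X=|\gamma|_v>1$, uniformly in $\xi\in\mathbb Q_v^n$,*
$$\int w_v(x)\,e_v(\gamma\cdot F(x)+\xi\cdot x)\,dx\ll X^{-R-4}.$$

*Proof.* Suppose first that $v=p$ and $X=p$. Take the largest $d$ with $|\gamma_d|_p=p$ and difference $d$ times. By (2) and (G1), the integral is $O(p^{-\sigma/2^d})$, which suffices.

In all other cases, let $\phi$ denote the phase. We claim that the integral is
$$\ll\operatorname{vol}\{x\in U_v:|\nabla\phi(x)|_v\le X^{3/4}\}+X^{-R-4}.$$
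If $v=p$ and $X=p^j$ with $j\ge2$, replace $x$ by $x+p^{\lceil j/2\rceil}y$ and average over $y\in\mathbb Z_p^n$. Only points with $|\nabla\phi|_p\le p^{\lceil j/2\rceil}\le X^{3/4}$ survive.

If $v=\infty$, use a smooth partition of unity at scale $X^{-1/2}$. After rescaling a piece to unit size, the derivatives of $\phi$ of order at least two are $O(1)$. If the piece contains a point with $|\nabla\phi|>X^{3/4}$, the rescaled gradient is $\gg X^{1/4}$. Integration by parts makes the total contribution of these pieces negligible. This proves the claim.

Put $\tau=1/(6D)$, and take the largest $d$ with $|\gamma_d|_v\ge X^{1-d\tau}$. The forms of higher degree contribute $O(X^{1-(d+1)\tau})$ to $\nabla\phi$, and $1-(d+1)\tau\ge3/4$. Divide by a largest coordinate of $\gamma_d$ and apply Lemma 10 with $\varepsilon\asymp X^{-\tau}$. The volume is $O(X^{-s/(12D^2)})$, which suffices. ∎

*Proof of Theorem 2.* The indicator of $x\equiv u\bmod M$ is an average of linear phases. So Proposition 9 applies with this condition inserted, and with the same error.

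For $\theta\in(\mathbb Q/\mathbb Z)^R$, let $S(\theta)$ be the mean value over $\mathbb Z^n$ of the periodic function $\mathbf 1[x\equiv u\bmod M]\,e(\theta\cdot F(x))$. Put $J(\beta)=\int w(x)e(\beta\cdot F(x))\,dx$.

Let $\alpha\in\mathfrak M$, with $\alpha_d=\theta_d+P^{-d}\beta_d$. Splitting into residue classes and comparing sums with integrals gives
$$P^{-n}\sum_{x\equiv u\bmod M}w(x/P)e(\alpha\cdot F(x))=S(\theta)J(\beta)+O(Q^{O(1)}M/P).$$
Take $Q$ to be a sufficiently small power of $P$. The arcs are then disjoint.

By Lemma 11, $J(\beta)\ll(1+|\beta|)^{-R-4}$. By Lemma 11 and the Chinese remainder theorem, $S(\theta)\ll q^{-R-3}$ for $\theta$ of order $q$, uniformly in $u$ and $M$. There are at most $q^R$ such $\theta$. We may therefore complete the sum over $\theta$ and the integral over $\beta$, with error $O(Q^{-1})$. Orthogonality gives $\sum_\theta S(\theta)=\prod_p\mu_p(u+M\mathbb Z_p^n)$, and the formula follows.

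The indicator of $(\mathbb Z_p^\times)^n$ is a combination of additive characters with total mass at most $2^n$. So Lemma 11 also gives
$$\mu_p(\mathbb Z_p^n)=1+O(p^{-3}),\qquad\mu_p((\mathbb Z_p^\times)^n)=(1-1/p)^n+O(p^{-3}).\tag{12}$$

As usual, Hensel's lemma shows that $\mu_p(E)>0$ if $E$ contains a nonsingular zero. The implicit function theorem shows that $\mu_\infty(w)>0$ if $w\ge0$ is positive at a nonsingular real zero. Choosing $u$, $M$ and $w$ to approximate given local points yields the Hasse principle and weak approximation. ∎

## 7. Proof of Theorem 3

By symmetry, it suffices to bound the sum in terms of $g_1$. Put $m=4D$. Partition $\{2,\dots,n\}$ into sets $K_1,\dots,K_m$, each of size at most $\lceil n/m\rceil$. Let $H_j$ be the subspace on which the coordinates in $K_j$ vanish. We difference along $H_1,\dots,H_m$, keeping all the equations.

For $0\le j\le m$, let $F^{(j)}$ be the system of forms
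$$\Delta_SF_k(x)\qquad(2\le k\le D,\ S\subset[j],\ |S|\le k)$$
in the integer variables $z=(x,h_1,\dots,h_j)$, where $h_l\in H_l$. It has at most $16^DR$ forms. Let $n_j$ be its number of variables and $\mathcal D_j$ the sum of its degrees. Write $z=(z',z'')$, where $z'$ lists the first coordinates of $x,h_1,\dots,h_j$.

**Rank.** We claim that both $F^{(j)}$ and its restriction to $z'=0$ have rank at least $n/4$.

Consider a nontrivial combination $\sum_Sa_S\cdot\Delta_SF_k(x)$, and take a minimal $S$ with $a_S\ne0$. Let $v$ range over
$$H=\{v:v_1=0\}\cap\bigcap_{l\in S}H_l.$$
This subspace has codimension at most $n/4+D+1$.

If $S=\emptyset$, set $x=v$ and all $h_l=0$. Otherwise set $x=0$, $h_l=v$ for $l\in S$, and $h_l=0$ for $l\notin S$. The combination becomes a positive multiple of $a_S\cdot F_k(v)$. For $S\ne\emptyset$, the multiplier is the number of surjections $[k]\to S$. By (G3), the rank is at least
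$$n-R-2(n/4+D+1)\ge n/4.$$

Since $n/4\ge2^{15D^3}16^DR$, Proposition 9 and (10) apply to these systems and to their subsystems.

**Differencing.** For $J\subset[j]$, put $x^J=x+\sum_{l\in J}h_l$. Define
$$\Sigma_j=P^{\mathcal D_j-n_j}\sum_{F^{(j)}(z)=0}\ \prod_{J\subset[j]}\Big(w(x^J/P)\prod_{i\notin K_1\cup\dots\cup K_j}g_i(x_i^J)\Big).$$
The sum to be bounded is $\Sigma_0$.

In $\Sigma_{j-1}$, apply Cauchy–Schwarz with outer variables $h_1,\dots,h_{j-1}$ and $(x_i)_{i\in K_j}$, keeping the multilinear equations in the outer sum. Let $\mathcal D'$ be the sum of the degrees of these equations. By (10), the outer sum has $O(P^{n_{j-1}-n+|K_j|-\mathcal D'})$ terms. The factors $g_i$ with $i\in K_j$ depend only on the outer variables, so they disappear.

The two copies of $x$ differ by some $h_j\in H_j$, and the resulting equations are equivalent to $F^{(j)}=0$. Also $\mathcal D_j=2\mathcal D_{j-1}-\mathcal D'$ and $n_j=n_{j-1}+n-|K_j|$. Hence $\Sigma_{j-1}^2\ll\Sigma_j$, and so
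$$|\Sigma_0|^{2^m}\ll\Sigma_m.$$

**The last sum.** The weight in $\Sigma_m$ is a smooth function of $z/P$ times
$$G(z')=\prod_{J\subset[m]}g_1(x_1^J).$$
For each fixed $z'$ with $|z'|\le P$, apply Proposition 9 in the variables $z''$. The leading forms and the set $\mathfrak M$ do not depend on $z'$, and the error is uniform. Now sum over $z'$.

For $\alpha\in\mathfrak M$, expand the smooth weight times $e(\alpha\cdot F^{(m)}(z))$ into linear phases in all of $z$, as in the proof of Proposition 9. Summing trivially over $|z''|\le P$ gives
$$\Sigma_m\ll Q^{-1}+Q^{O(1)}\sup_\xi\Big|P^{-m-1}\sum_{z'}G(z')e(\xi\cdot z')\Big|.$$

The linear phase can be distributed among the vertices $J=\emptyset,\{1\},\dots,\{m\}$. The Gowers–Cauchy–Schwarz inequality then bounds the supremum by $O(\|g_1\|_{U^m})$.

Take $Q$ to be a small power of $\min(P,\|g_1\|_{U^m}^{-1})$. If this is less than $Q_0$, use (10) instead. ∎

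## 8. Proof of Theorem 1

Let $N=\lfloor P\rfloor$ and $y=\exp((\log N)^{1/10})$. On $[1,N]$, define the Cramér model
$$\Lambda_y(x)=\prod_{p<y}(1-1/p)^{-1}\mathbf 1[p\nmid x].$$
We use the following known estimate for the von Mangoldt function $\Lambda$ on $[1,N]$. For all fixed $m$ and $A$,
$$\|\Lambda-\Lambda_y\|_{U^m}\ll_{m,A}(\log N)^{-A}.\tag{13}$$
It follows from Leng's theorem [Le, Theorem 6], which compares $\Lambda$ with its Siegel model and rests on [LSS]. One passes from the Siegel model to $\Lambda_y$ by [TT, Theorem 2.5] and Siegel's theorem. The constant is ineffective.

Proper prime powers contribute $O(N^{-c})$ to the norm, for some $c>0$. So (13) also holds with $\Lambda$ replaced by $\Lambda'(x)=\mathbf 1[x\text{ prime}]\log x$.

Both $\Lambda'$ and $\Lambda_y$ are $O(\log P)$. Replace $\Lambda'$ by $\Lambda_y$ one coordinate at a time, using Theorem 3 and (13). The sum in Theorem 1 changes by $O_A(P^{n-\mathcal D}(\log P)^{-A})$ for every $A$. It remains to evaluate
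$$\Sigma=P^{\mathcal D-n}\sum_{F(x)=0}w(x/P)\prod_i\Lambda_y(x_i).$$

Suppose $\mu_p((\mathbb Z_p^\times)^n)=0$ for some $p$. By nonsingularity, $F$ then has no zero in $(\mathbb Z_p^\times)^n$. So $\Sigma=0$ for large $P$, as required.

Otherwise, define a multiplicative function on squarefree numbers by
$$\lambda(p)=1-\frac{\mu_p((\mathbb Z_p^\times)^n)}{\mu_p(\mathbb Z_p^n)}.$$
Then $0\le\lambda(p)<1$, and (12) gives $\lambda(p)=n/p+O(p^{-2})$. Put $X=\mu_\infty(w)\prod_p\mu_p(\mathbb Z_p^n)$. For squarefree $q$, summing Theorem 2 over residue classes modulo $q$ gives
$$P^{\mathcal D-n}\sum_{\substack{F(x)=0\\q\mid x_1\cdots x_n}}w(x/P)=\lambda(q)X+O(q^{n+1}P^{-\delta}).$$

This is a sieve problem of dimension $n$. The fundamental lemma [IK, Lemma 6.3], at level $P^{\delta/(2n+4)}$, gives for some $c>0$
$$\Sigma=X\prod_{p<y}\frac{1-\lambda(p)}{(1-1/p)^n}\Big(1+O\big(e^{-c(\log P)^{9/10}}\big)\Big)+O(P^{-\delta/3}).$$
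By (12), each factor of the product is $1+O(p^{-3})$. Extending the product to all primes therefore costs $O(y^{-2})$, and gives the constant in Theorem 1.

Finally, suppose the stated local zeros exist. Then every $p$-adic factor is positive. By homogeneity there is a real zero in $(0,1)^n$, and we may choose $w$ positive at it. The main term is then positive, so there are infinitely many zeros in primes. ∎
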